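# The Komlós–Major–Tusnády theorem for quasimorphisms, expanding maps and random walks on groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every vector-valued quasimorphism of a random word with an exponential moment stays within $O(\log n)$ of a Brownian motion. No regularity is assumed, and the rate is optimal. We deduce the conjecture of Cuny, Dedecker, Korepanov and Merlevède that this rate holds for nonuniformly expanding maps with exponential tails, which was open even for the doubling map. We obtain the same rate for Axiom A flows, products of random matrices, random walks on Gromov hyperbolic spaces, and the distance travelled by a geodesic in a Galois cover with hyperbolic deck group.

## 1. Introduction

Say that an $\mathbb R^d$-valued process $(Z_t)$, in discrete or continuous time, has the **KMT property** if, on an extension of its probability space,
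$$Z_t=mt+B_t+O(\log t)\quad\text{almost surely},$$
where $m\in\mathbb R^d$ and $B$ is a centred, possibly degenerate, Brownian motion.

If $|Z_t-Z_s|\le C(1+|t-s|)$ and $B\ne0$, the error cannot be $o(\log t)$. Indeed, by the Erdős–Rényi law, before time $t$ the process $B$ has increments of order $\sqrt\varepsilon\log t$ over intervals of length $\varepsilon\log t$.

### Previous results

For i.i.d. sums with an exponential moment, the KMT property is due to Komlós, Major and Tusnády [KMT] when $d=1$, and to Zaitsev [Z] in general. Merlevède and Rio [MR] extended it to bounded functionals of geometrically ergodic Markov chains, and Bashtova and Shashkin [BaS] to regenerative processes. These extensions split the process into exactly additive independent pieces. Without such a splitting, the best results I know are the following.

* **Dynamical systems.** Gouëzel [G1] obtained the error $o(n^{1/4+\varepsilon})$ in any dimension from a spectral gap. Following Berkes–Liu–Wu [BLW] and Korepanov [K], Cuny, Dedecker, Korepanov and Merlevède [CDKM] obtained $O(\log^2n)$ for real Hölder observables of nonuniformly expanding maps with exponential tails. They conjectured $O(\log n)$ for the doubling map, and expected it for all such maps.
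* **Random matrices.** Cuny, Dedecker and Merlevède [CDM] obtained $O(\log^3n)$ under an exponential moment, and $O(\log^2n)$ for compact support.
* **Hyperbolic spaces.** The central limit theorem and the law of the iterated logarithm are known for random walks [BQ1, MS, Ch]. Astudillo Hernandez and Stadlbauer [AS] recently obtained $o(t^{1/4+\varepsilon})$ for Gibbs-driven walks on hyperbolic groups and for geodesic flows on covers. Their result concerns a Green-type distance. It applies to the true distance under an additional strong hyperbolicity assumption.
* **Arbitrary quasimorphisms.** Central limit theorems and laws of the iterated logarithm are due to Björklund and Hartnick [BH] for random walks, and to Carrasco and Rodriguez Hertz [CR] for Markov measures.

### Results

Let $(A,\mu)$ be a probability space and $A^*$ the set of finite words in $A$. A measurable map $Q:A^*\to\mathbb R^d$ is a *quasimorphism* if
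$$D:=\sup_{u,v\in A^*}|Q(uv)-Q(u)-Q(v)|<\infty .$$

**Theorem 1.** *Let $\xi_i$ be i.i.d. with law $\mu$. Let $Q$ be a quasimorphism such that $|Q(\xi_1)|$ has an exponential moment. There are $m\in\mathbb R^d$, constants $C,c>0$ and, on an extension of the probability space, a Brownian motion $B$ such that*
$$\mathbb P\Big(\max_{k\le n}|Q(\xi_1\cdots\xi_k)-km-B_k|>C\log n+x\Big)\le Ce^{-cx}\qquad(n\ge1,\ x\ge0).$$

Below, a *Gibbs measure* is the equilibrium state of a Hölder potential on a transitive subshift of finite type. Nonuniformly expanding maps are defined in Section 6. Part (a) of the next theorem proves the conjecture of [CDKM], in every dimension.

**Theorem 2.** *The following processes have the KMT property.*

*(a) Birkhoff sums of an $\mathbb R^d$-valued Hölder observable of a nonuniformly expanding map with exponential tails, under the physical measure.*

*(b) The process $Q(x_0\cdots x_{n-1})$ under a Gibbs measure, for any quasimorphism $Q$ on admissible words.*

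*(c) Ergodic integrals of an $\mathbb R^d$-valued Hölder observable of a suspension flow with Hölder roof over a Gibbs measure.*

By Bowen's coding, this covers Axiom A diffeomorphisms and flows.

Call a semigroup of isometries of a geodesic Gromov hyperbolic space $(X,d)$ *non-elementary* if it contains two loxodromics with disjoint fixed point sets. The space need not be proper. Fix $o\in X$.

**Theorem 3.** *Let $\Pi_n=g_1\cdots g_n$ with $g_i$ i.i.d.*

*(a) Suppose the $g_i$ lie in a countable group of isometries of $X$, their support generates a non-elementary semigroup, and $d(o,g_1o)$ has an exponential moment. Then $d(o,\Pi_no)$ has the KMT property.*

*(b) Suppose the $g_i$ lie in $\mathrm{GL}_k(\mathbb R)$ with $k\ge2$, their law is strongly irreducible and proximal, and $\log\max(\|g_1\|,\|g_1^{-1}\|)$ has an exponential moment. Then $\log\|\Pi_n\|$ has the KMT property.*

The last theorem settles the fluctuation problem studied in [AS], for the true distance and with the optimal error.

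**Theorem 4.** *(a) Label the symbols of a subshift by isometries $g(\cdot)$ of $X$. Suppose that the products along loops at some symbol form a non-elementary semigroup. Under any Gibbs measure, $d(o,g(x_0)\cdots g(x_{n-1})o)$ has the KMT property. This includes every word metric on a hyperbolic group.*

*(b) Let $\Gamma$ act freely and convex cocompactly on a proper CAT$(-1)$ space $X$. Let $N\lhd\Gamma$ be such that $\Gamma/N$ is non-elementary hyperbolic, and put $Y=X/N$. Choose a geodesic of $X/\Gamma$ according to the Bowen–Margulis–Sullivan measure, or any Hölder equilibrium state, and let $\mathbf c$ be a lift to $Y$. Then*
$$d_Y(o,\mathbf c(t))=mt+\sigma B_t+O(\log t)\quad\text{a.s.},$$
*where $B$ is a standard Brownian motion and $m>0$. Moreover, $\sigma>0$ if and only if $N\neq\{1\}$.*

### Method

The proof of Theorem 1 does not use the classical KMT theorem. It has two parts.

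First, a bounded defect forces the third moment to be $O(n)$ (Section 2). Almost additivity alone suggests only $O(n\log n)$. We gain the logarithm by adapting the argument of Dekking and Host [DH] for maxima of branching random walks.

Second, we observe the path in Gaussian noise and build the Brownian motion from the innovations (Section 4). This is a form of Eldan's stochastic localization [E], which was applied to central limit theorems in [EMZ]. The new ingredient is the schedule of observations. A front moves from left to right, and at distance $r$ ahead of it the path is known to precision $\sqrt{r/K}$. These observations are weak enough for a perturbative analysis. For a large constant $K$, they are also strong enough to screen each scale from the errors made at other scales. Each dyadic scale then contributes $O(1)$.

Sections 5–8 reduce Theorems 2–4 to Theorem 1. Throughout, $C,c$ are positive constants that may change from line to line. In Sections 2–4, intervals of positions consist of integers.

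## 2. The third moment

### 2.1 Normalization

Index the letters by $\mathbb Z$. Write $Q(I)$ for the value of $Q$ on the word $(\xi_i)_{i\in I}$, and set $Q(\emptyset)=0$. The sequence $\mathbb EQ(0,n]$ is additive up to $D$, so it is within $D$ of some $nm$. Subtracting $m$ times the length, we assume $m=0$.

As in [BH], we pass to a harmonic representative. Put
$$Q_{p,q}(w)=\mathbb E\,Q(\xi_1\cdots\xi_p\,w\,\xi_{p+1}\cdots\xi_{p+q})-\mathbb E\,Q(0,p+|w|+q].$$
Then $Q_{p,q}(\emptyset)=0$ and $|Q_{p,q}-Q|\le5D$. Also $\int Q_{p,q}(aw)\,d\mu(a)=Q_{p+1,q}(w)$, and similarly on the right.

Average over $0\le p,q<N$. Along a subsequence of $N$, the averages converge weakly in $L^2(\mu^{\otimes k})$ for every $k$. The limit has a version everywhere within $5D$ of $Q$. Replacing $Q$ by this version and enlarging $D$, we may assume
$$\int Q(aw)\,d\mu(a)=Q(w)=\int Q(wa)\,d\mu(a)\quad\text{for a.e. }w.$$

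For $x\le y$, put
$$h_{xy}=Q[x,y]-Q[x+1,y]-Q[x,y-1]+Q[x+1,y-1],\qquad v(r)=\mathbb E|h_{0r}|^2 .$$
The variable $h_{xy}$ depends only on $\xi_x,\dots,\xi_y$. It integrates to zero in $\xi_x$ and in $\xi_y$. Hence the $h_{xy}$ are orthogonal, and $Q(I)=\sum_{x\le y\text{ in }I}h_{xy}$.

The defect of cutting $I$ after position $b$ is
$$\Delta_I(b)=\sum_{x,y\in I,\ x\le b<y}h_{xy},\qquad|\Delta_I(b)|\le D .$$
Letting $I$ increase to $\mathbb Z$ gives $\sum_r r\,v(r)\le D^2$.

Put $S_n=Q(0,n]$ and $\Sigma=\sum_r\mathbb E\,h_{0r}h_{0r}^{\mathsf T}$. Then $\operatorname{Cov}S_n=n\Sigma+O(1)$, and the component of $S_n$ in $\ker\Sigma$ vanishes almost surely. After a projection and a linear change of variables, we may assume
$$\mathbb ES_n=0,\qquad \operatorname{Cov}S_n=n\,\mathrm{Id}+O(1).\tag{2.1}$$

The increments $X_k=S_k-S_{k-1}$ are martingale differences with $|X_k|\le|Q(\xi_k)|+D$. Therefore, for $|\lambda_k|\le c$ and $0\le\lambda\le c$,
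$$\mathbb E\,e^{\sum\lambda_k\cdot X_k}\le e^{C\sum|\lambda_k|^2},\qquad \mathbb E\,e^{\lambda|S_n|}\le Ce^{Cn\lambda^2}.\tag{2.2}$$

### 2.2 Interactions are summable over scales

Define
$$a_j^2=\sum_{2^j\le r<2^{j+1}}r\,v(r),\qquad \varepsilon(\ell)^2=\ell\sum_{r\ge\ell/4}v(r).$$
We know that $\sum a_j^2\le D^2$. We also have
$$\varepsilon(2^i)\le\sum_{j\ge i-2}2^{(i-j)/2}a_j.\tag{2.3}$$

**Proposition 2.1.** *We have $\sum_ja_j<\infty$, and hence $\sum_i\varepsilon(2^i)<\infty$.*

*Proof.* We may treat each coordinate separately, so let $Q$ be real. Constants $C$ in this proof are absolute. Fix integers $p\ge8$, $0\le q<p$ and $L\ge1$, and put $\ell_m=2^{pm+q+2}$.

An interval $I=(s,s+\ell_m]$ has *level* $m$ and centre $s+\ell_m/2$. If $m\ge1$, its *children* $J,J'$ are the intervals of level $m-1$ immediately to the left and right of the centre.

At level $0$, let $\mathcal C(I)$ consist of the centre of $I$. At higher levels, let $\mathcal C(I)=\mathcal C(J)\cup\mathcal C(J')$. This set lies in the middle half of $I$. Put
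$$M_I^+=\max_{\mathcal C(I)}\Delta_I,\qquad M_I^-=\min_{\mathcal C(I)}\Delta_I,\qquad w_I=M_I^+-M_I^-\in[0,2D].$$

*Step 1: an approximate recursion.* Let $\Theta_I$ be the sum of $h_{xy}$ over $x\in I$ to the left of $J$ and $y\in I$ to the right of $J'$. For $b\in\mathcal C(J)$, the difference $\Delta_I(b)-\Delta_J(b)-\Theta_I$ is the sum of $h_{xy}$ over three sets of pairs in $I$:

1. $x$ to the left of $J$, and $y\in J$ with $y>b$;
2. $x$ to the left of $J$, and $y\in J'$;
3. $x\in J$ with $x\le b$, and $y$ to the right of $J$.

In each set, one endpoint lies in a fixed interval of length $\ell_{m-1}$, and $y-x\ge\ell_{m-1}/4$. So each sum has $L^2$ norm at most $\varepsilon(\ell_{m-1})$.

The first sum, grouped by $y$, consists of martingale differences. The third, grouped by $x$, consists of reversed martingale differences. Doob's inequality therefore controls the maximum over $b$. The same holds for $J'$. We obtain a variable $E_I$ with $\|E_I\|_2\le\varepsilon_m:=C\varepsilon(\ell_{m-1})$ and
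$$|M_I^+-\Theta_I-\max(M_J^+,M_{J'}^+)|\le E_I,\qquad |M_I^--\Theta_I-\min(M_J^-,M_{J'}^-)|\le E_I.\tag{2.4}$$
Subtracting gives
$$w_I+2E_I\ge\max(w_J,w_{J'}),\qquad w_I+2E_I\ge\min(w_J,w_{J'})+|M_J^+-M_{J'}^+|.\tag{2.5}$$
The variables attached to $J$ and $J'$ are independent and have the same law.

*Step 2: the fluctuations are summable.* Put $\mathcal E=D+\sum_{m=1}^L\varepsilon_m$. For $I$ of level $m$, put
$$\bar w_m=\mathbb Ew_I,\quad\alpha_m=\mathbb E(w_I-\bar w_m)_+,\quad s_m^\pm=\|(w_I-\bar w_m)_\pm\|_2 .$$
By (2.5) and Jensen's inequality, $\bar w_m+2\varepsilon_m\ge\bar w_{m-1}+\alpha_{m-1}$. Since $0\le\bar w_m\le2D$, telescoping gives
$$\sum_{m=1}^L\delta_m\le C\mathcal E,\qquad\text{where }\delta_m=\alpha_{m-1}+|\bar w_m-\bar w_{m-1}|+2\varepsilon_m .$$

For i.i.d. variables $U,U'\ge0$ we have $\mathbb E\min(U,U')^2\le(\mathbb EU)^2$. Consequently $\|\max(U,U')\|_2\ge\sqrt2\|U\|_2-\mathbb EU$. Apply these facts to the positive and negative parts of $w_J-\bar w_{m-1}$. With (2.5), they give
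$$s_m^+\ge\sqrt2\,s_{m-1}^+-\delta_m,\qquad s_m^-\le\delta_m .$$
Since $s_0^\pm=0$ and $s_L^+\le2D$, summation yields $\sum_{m\le L}(s_m^++s_m^-)\le C\mathcal E$.

The second inequality in (2.5) now shows that the standard deviations of $M_I^+$, summed over the levels $m\le L$, total at most $C\mathcal E$. The variable $\Theta_I$ is centred, so (2.4) gives
$$\sum_{m=1}^L\|\Theta_{I_m}\|_2\le C\mathcal E,\tag{2.6}$$
where $I_m$ is any interval of level $m$.

*Step 3: absorbing the errors.* If $4\ell_{m-1}\le r\le\ell_m/2$, at least $r/2$ of the pairs in $\Theta_{I_m}$ have $y-x=r$. Writing $\ell_{m-1}=2^i$, orthogonality and Cauchy–Schwarz give
$$\|\Theta_{I_m}\|_2\ge(2p)^{-1/2}\sum_{j=i+2}^{i+p-2}a_j .$$
Sum (2.6) over $0\le q<p$. Then $i$ takes each value in $[2,pL+1]$ once. Put $A_L=\sum_{j\le pL+3}a_j$. Using (2.3) and $a_j\le D$, we obtain
$$\frac{p-3}{\sqrt{2p}}\,(A_L-pD)\le C(pD+A_L).$$
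For a sufficiently large absolute constant $p$, this bounds $A_L$ independently of $L$. ∎

**Corollary 2.2.** *All third moments of $S_n$ are $O(n)$.*

*Proof.* By polarization, we may assume that $Q$ is real. The martingale property gives
$$\mathbb ES_n^3=\sum_k\mathbb EX_k^3+3\sum_{i<k}\mathbb EX_iX_k^2 .$$
The first sum and the pairs with $k=i+1$ contribute $O(n)$.

The other pairs split into products $P\times R$ of dyadic intervals of equal length $\ell$, which are not adjacent but have adjacent parents. We truncate $R$ at $n$. There are $O(n/\ell)$ such products for each $\ell$. Each contributes $\mathbb E[S_PS_R^2]$, where $S_P=\sum_{i\in P}X_i$.

We have $|S_P-Q(P)|\le D$ and $S_R=Q(R)+\Delta$, where
$$\Delta=\sum_{0<x<\min R,\ y\in R}h_{xy},\qquad|\Delta|\le D.$$
Since $S_P$ is centred and independent of $Q(R)$,
$$\mathbb E[S_PS_R^2]=2\,\mathbb E[Q(P)Q(R)\Delta]+O(\sqrt\ell).$$
Terms of $\Delta$ with $x\notin P$ contribute nothing, by integration in $\xi_x$. The remaining terms have total $L^2$ norm at most $\varepsilon(\ell)$. Also $\|Q(P)Q(R)\|_2\le C\ell$. Thus
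$$|\mathbb ES_n^3|\le Cn\Big(1+\sum_i\big(\varepsilon(2^i)+2^{-i/2}\big)\Big)\le Cn.\qquad∎$$

## 3. Approximate Gaussian integration by parts

For $\zeta\in\mathbb C^d$, let $\phi_n(\zeta)=\mathbb Ee^{\zeta\cdot S_n}$. The dot product is bilinear.

**Lemma 3.1.** *For $|\operatorname{Re}\zeta|\le c$,*
$$|\phi_n(\zeta)-e^{n\zeta\cdot\zeta/2}|\le C\big(n^{-1/2}+n|\zeta|^3\big)e^{Cn|\operatorname{Re}\zeta|^2}.$$

*Proof.* By (2.2), there is $b>0$ such that $|\phi_n-1|\le1/4$ on the ball $|\zeta|\le bn^{-1/2}$. Let $\Lambda_n=\log\phi_n$ on this ball. Let $R_n$ be $\Lambda_n$ minus its Taylor polynomial of degree three.

For $n\ge2$, put $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$. Bounded defect gives $\Lambda_n-\Lambda_{n_1}-\Lambda_{n_2}=O(n^{-1/2})$ on the ball. By Cauchy's estimates and the Schwarz lemma,
$$|R_n-R_{n_1}-R_{n_2}|\le Cn^{3/2}|\zeta|^4 .$$
Since $n_1^{3/2}+n_2^{3/2}\le\frac34n^{3/2}$, induction gives $|R_n|\le Cn^{3/2}|\zeta|^4$. Together with (2.1) and Corollary 2.2, this shows that
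$$|\Lambda_n(\zeta)-n\zeta\cdot\zeta/2|\le Cn^{-1/2}\qquad(|\zeta|\le bn^{-1/2}).\tag{3.1}$$
This proves the lemma on the ball. If $n|\zeta|^3\ge b^3$, the lemma follows directly from (2.2).

In the remaining case, cut $(0,n]$ into $k\le Cn|\zeta|^2$ intervals, with lengths between $c|\zeta|^{-2}$ and $b^2|\zeta|^{-2}$. Then $k|\zeta|\le Cn|\zeta|^3\le C$. Replacing $S_n$ by the sum of $Q$ over these intervals changes $\phi_n$ by at most $Ck|\zeta|e^{Cn|\operatorname{Re}\zeta|^2}$. By (3.1), the resulting product equals $\exp(n\zeta\cdot\zeta/2+O(k|\zeta|))$. ∎

**Lemma 3.2.** *There are $c_0,C>0$ with the following property. Let $\rho\ge1$ be an integer, $0\le a\le1/\rho$, and $z\in\mathbb R^d$ with $|z|\le\tau\le c_0$. Let $\mathbb E^\circ$ denote expectation under a law on $A^\rho$ whose density with respect to $\mu^{\otimes\rho}$ is proportional to*
$$\exp\big(z\cdot S_\rho-\tfrac a2|S_\rho|^2+R\big),\qquad\text{where }|R|\le2D\tau+2Da|S_\rho|+2D^2a .$$
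*Then*
$$\mathbb E^\circ|S_\rho|\le C(\sqrt\rho+\rho\tau),\qquad \big|\mathbb E^\circ[S_\rho-\rho(z-aS_\rho)]\big|\le Ce^{C\rho\tau^2}.$$

*Proof.* Write $S=S_\rho$. The normalizing constant is at least $c$, by Jensen's inequality. So the density is at most $Ce^{z\cdot S}$. For $\lambda=\tau+c_0\rho^{-1/2}$, (2.2) gives $\mathbb E^\circ e^{\lambda|S|}\le Ce^{C\rho\lambda^2}$. Jensen's inequality yields the first bound.

For the second bound, it suffices to estimate the unnormalized expectation. Dropping $R$ changes it by at most
$$C\,\mathbb E\big[(|S|+\rho\tau)(\tau+a|S|+a)e^{z\cdot S}\big]\le Ce^{C\rho\tau^2}.$$
What remains is $(1+a\rho)\nabla F(z)-\rho zF(z)$, where
$$F(z)=\mathbb Ee^{z\cdot S-a|S|^2/2}=\mathbb E\,\phi_\rho(z+i\sqrt a\,\mathsf g)$$
and $\mathsf g$ is a standard Gaussian vector.

Let $F_0$ be the same function with $S$ replaced by an $N(0,\rho\,\mathrm{Id})$ vector. The expression vanishes for $F_0$, by Gaussian integration by parts. Lemma 3.1 gives $|F-F_0|\le C\rho^{-1/2}e^{C\rho\tau^2}$ on the complex ball of radius $c\rho^{-1/2}$ about $z$. By Cauchy's estimate, $|\nabla(F-F_0)(z)|\le Ce^{C\rho\tau^2}$. The second bound follows. ∎

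## 4. Proof of Theorem 1

We first work with $n=2^\nu\ge2$ and the *sites* $1,\dots,n$. For a function $f$ on the sites, put $f(0)=0$ and
$$\nabla f(y)=f(y)-f(y-1),\qquad\nabla f(n+1)=0,\qquad Lf(y)=\nabla f(y)-\nabla f(y+1).$$
Then $L^{-1}(y,z)=\min(y,z)$.

### 4.1 The observations and the coupling

Let $K=16\cdot14^3$ and $\chi(u)=\min(1,u_+)$. For real $t\in[-n,n]$, set
$$V_t(b)=\sum_{j\ge0:\ 2^j\mid b}K2^{-j}\,\chi\big(2-2^{-j}(b-t)\big).$$
We call the $j$-th term *level $j$*. It increases while $b-t$ falls from $2^{j+1}$ to $2^j$. Note that $V_{-n}=0$.

Take independent standard $\mathbb R^d$-valued Brownian motions $\beta_b$, independent of the letters. Define
$$W_t(b)=\beta_b(V_t(b)),\qquad Y_t(b)=V_t(b)S_b+W_t(b),\qquad\mathcal F_t=\sigma(Y_s:s\le t).$$

We use two standard facts of filtering theory. First, by Bayes' formula, the law of the letters given $\mathcal F_t$ has density proportional to
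$$\exp\sum_b\big(Y_t(b)\cdot S_b-\tfrac12V_t(b)|S_b|^2\big).\tag{4.1}$$
Second, the innovation process
$$\widehat W_t=Y_t-\int_{-n}^tV_s'\,\mathbb E[S\mid\mathcal F_s]\,ds$$
is a continuous $\mathcal F_t$-martingale with the same quadratic covariation as $W$. By Lévy's theorem, it has the law of $W$. Here $S=(S_b)_b$, and $V_t$ is viewed as a diagonal matrix.

Put
$$G_t=(L+V_t)^{-1},\qquad M_t=\int_{-n}^tG_s\,d\widehat W_s .$$
Since $G'=-GV'G$, the Gaussian martingale $M_t$ has covariance $L^{-1}-G_t$ in each coordinate.

Define $B$ to be $M_n$ plus an independent centred Gaussian vector with covariance $G_n\otimes\mathrm{Id}$. Then $(B_k)_{k\le n}$ is a standard Gaussian random walk. Moreover, $B_k-M_t(k)$ has covariance $G_t(k,k)\,\mathrm{Id}$.

Differentiation gives
$$d(G_tY_t)=dM_t+G_tV_t'\,\mathbb E[S-G_tY_t\mid\mathcal F_t]\,dt,\qquad S-G_tY_t=G_t(LS-W_t).$$
Fix a site $k$ and put $f_t=G_tV_t'G_t\mathbf 1_k$. For every $T\in[-n,n]$,
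$$S_k-B_k=(S-G_TY_T)(k)+\big(M_T(k)-B_k\big)+\int_{-n}^T\mathbb E\big[\langle f_t,LS-W_t\rangle\mid\mathcal F_t\big]dt.\tag{4.2}$$

Fix $t>-n$. Call a site $b$ *active* if $V_t(b)>0$. The definition of $V$ gives the following facts.

* The site $n$ is active. Always $V_t\le2K$, and $V_t(b)\ge K$ if $b\le t+1$.
* Each level has started at no more than two sites $b>t$.
* At a site with $b-t>2^j$, only levels $i\ge j$ have started. So at most one active site has $b-t\in(2^j,2^{j+1}]$.

The active sites cut $(0,n]$ into *blocks* $J=(s,s']$. Put
$$N_J=\sum_{b\ge s'}W_t(b),\qquad Z_J=S_{s'}-S_s-|J|N_J .$$
At inactive sites $Lf_t=0$. So $\nabla f_t$ has a constant value $\nabla f_t(J)$ on each block. Summation by parts gives
$$\langle f_t,LS-W_t\rangle=\sum_J\nabla f_t(J)\,Z_J.\tag{4.3}$$

Define the *scale* of a site by
$$r(y)=\begin{cases}y-t,&y-t\ge1,\\ 2^{\,y-t-1},&y-t<1.\end{cases}$$
Put $\kappa(y,z)=\min\big(r(y)/r(z),\,r(z)/r(y)\big)$ and $r_J=r(s')$. If $r_J\le1$, then $|J|=1$. If $r_J>1$, the facts above give
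$$|J|\le r_J,\qquad\sum_{b\ge s'}V_t(b)\le 8K/r_J.\tag{4.4}$$

### 4.2 Screening

**Lemma 4.1.** *If $z\ge t+1$, then for all sites $y$,*
$$|\nabla_yG_t(y,z)|\le\min\big(1,C\kappa(y,z)^3\big).$$
*If also $y\ge t+1$, then $G_t(y,z)\le C\min(r(y),r(z))\,\kappa(y,z)^3$. Finally, for a.e. $t$ with $R=k-t\ge1$,*
$$|\nabla f_t(y)|\le CR^{-1}\kappa(y,k)^2.\tag{4.5}$$

*Proof.* Let $g=G_t(\cdot,z)$. It is nonnegative by the maximum principle, and
$$\nabla g(y+1)-\nabla g(y)=V_t(y)g(y)-\mathbf 1_{y=z}.$$
Thus $\nabla g$ is nonnegative and increasing on $[1,z]$. It is nonpositive and increasing on $[z+1,n+1]$. The equation at $z$ gives $|\nabla g|\le1$.

Let $y<y'$ be sites that are both at most $z$ or both greater than $z$. Suppose that $r=y-t\ge1$ and $y'-t\ge13r$. Choose $j$ with $2^{j-1}\in[2r,4r)$, and a multiple $b$ of $2^j$ with $b-t\in(2^{j-1},3\cdot2^{j-1}]$. Then
$$y+r<b<y'-r,\qquad V_t(b)\ge K2^{-j-1}\ge K/(16r).$$
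If $y'\le z$, then $g(b)\ge r\nabla g(y)$, so
$$\nabla g(y')\ge V_t(b)g(b)\ge14^3\,\nabla g(y).$$
If $y>z$, then $g(b)\ge r|\nabla g(y')|$, so $|\nabla g(y)|\ge14^3|\nabla g(y')|$.

The least admissible $y'$ has $y'-t\le14r$. Iteration proves the gradient bound for $y\ge t+1$. For $y<t+1$, we have $V_t(y)\ge K$ and $g(y)\ge\nabla g(y)$. Hence $\nabla g(y+1)\ge8\nabla g(y)$, which extends the bound to these sites.

For $y\le z$, the bound on $G_t(y,z)$ follows by summing gradients. The other case follows by symmetry.

Finally, $f_t=\sum_bG_t(\cdot,b)V_t'(b)G_t(b,k)$. The sites with $V_t'(b)\ne0$ have $r(b)>1$ and $V_t'(b)\le4K/r(b)^2$. There is at most one of them in each dyadic range of scales. For these sites,
$$V_t'(b)G_t(b,k)\le CR^{-1}\kappa(b,k)^2.$$
Now (4.5) follows from $\kappa(y,b)\kappa(b,k)\le\kappa(y,k)$ and $\sum_b\kappa(y,b)\le C$, the sum being over these sites. ∎

### 4.3 One block

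Let $W_t^{(i)}(b)$ be the part of $W_t(b)$ accumulated during level $i$. Put
$$U_i(t)=2^{i/2}\sum_{b>t}|W_t^{(i)}(b)| .$$
This is a sum of at most two norms of Gaussian vectors, each with covariance at most $K\,\mathrm{Id}$. It is independent of $\mathcal F_{t-2^{i+1}}$. For $t\le-n$, let $U_i(t)=0$ and let $\mathcal F_t$ be trivial.

Choose $c_1>0$ such that $\mathbb Ee^{c_1U_i(t)^2}\le2$ for all $i,t$. Define
$$p_i(t)=\log\mathbb E\big[e^{c_1U_i(t)^2}\mid\mathcal F_t\big]\ge0 .$$
Then
$$\mathbb E\big[e^{p_i(t)}\mid\mathcal F_{t-2^{i+1}}\big]\le2.\tag{4.6}$$

**Lemma 4.2.** *Let $J=(s,s']$ be a block with $r=r_J\in(2^j,2^{j+1}]$ and $j\ge0$. Then*
$$\big|\mathbb E[Z_J\mid\mathcal F_t]\big|\le C\Big(1+\sum_{i\ge j}2^{(j-i)/2}p_i(t)\Big)+\omega_J,$$
*where $\omega_J\ge0$ and $\mathbb E\omega_J\le Ce^{-cr}$.*

*Proof.* Omit $t$ from the notation. Sums over $b$ run over $b\ge s'$. Put
$$a=\sum_bV(b)\le8K/r,\qquad N^*=\sum_b|W(b)|\le\sum_{i\ge j}2^{-i/2}U_i .$$
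Let $q$ be the average of the $p_i$, $i\ge j$, with weights proportional to $2^{(j-i)/2}$. Convexity and Hölder's inequality give a constant $c_2>0$ with
$$\mathbb E\big[e^{c_2r(N^*)^2}\mid\mathcal F\big]\le e^q,\qquad\mathbb Ee^q\le2.\tag{4.7}$$

Let $h=\lceil C_*(1+q)\rceil$, where the large constant $C_*$ is chosen below. On the event $\{h\le r\}$, divide $J$ into at most $h$ intervals of length at most $2r/h$. This partition is $\mathcal F$-measurable, so we may treat it as fixed.

Let $I$ be one of its intervals, with length $\rho$. Let $\mathbb E^\circ$ denote conditional expectation given $\mathcal F$ and all letters outside $I$.

For $b\ge s'$, write $S_b=S_b^I+Q(I)+d_b$. Here $S_b^I$ is the sum of $Q$ over the two components of $(0,b]\setminus I$, and $|d_b|\le2D$. The quantities
$$z_b=Y(b)-V(b)S_b^I,\qquad z=\sum_bz_b,\qquad\tau=\sum_b|z_b|$$
are fixed under $\mathbb E^\circ$.

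The values $S_b$ with $b\le s$ do not depend on the letters in $I$, and no site strictly between $s$ and $s'$ is active. By (4.1), the conditional law of these letters therefore has the form considered in Lemma 3.2.

Since $W(b)=z_b-V(b)(Q(I)+d_b)$, we have
$$|N_J-(z-aQ(I))|\le2Da,\qquad\tau\le N^*+a(|Q(I)|+2D).\tag{4.8}$$
Also $a\rho\le16K/C_*$.

Suppose that $\tau\le c_0$. Apply $\mathbb E^\circ$ to the second inequality in (4.8), and use the first bound of Lemma 3.2. For large $C_*$, this gives
$$\tau\le\mathbb E^\circ N^*+C\rho^{-1/2}+\tau/2 .$$
The second bound of Lemma 3.2 and Jensen's inequality then give
$$\big|\mathbb E^\circ[Q(I)-\rho N_J]\big|\le C\,\mathbb E^\circ e^{C_3\rho(N^*)^2},$$
where $C_3$ does not depend on $C_*$. Enlarge $C_*$ so that $C_3\rho\le c_2r/(1+q)$. By (4.7) and Jensen's inequality,
$$\big|\mathbb E[(Q(I)-\rho N_J)\mathbf 1_{\tau\le c_0}\mid\mathcal F]\big|\le C .$$
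The sum of $Q(I)-|I|N_J$ over the partition differs from $Z_J$ by at most $Dh$. These terms therefore contribute at most $C(1+q)$.

It remains to treat the cases $h>r$ and $\tau>c_0$. By (4.8), they are contained in the event
$$\mathcal B=\{h>r\}\cup\Big\{N^*+a\big(\max_{I\subset J}|Q(I)|+2D\big)>c_0\Big\}.$$
By (4.7), (2.2) and a union bound, $\mathbb P(\mathcal B)\le Ce^{-cr}$. The omitted contributions are at most
$$\omega_J=\mathbb E\Big[\mathbf 1_{\mathcal B}\Big(\sum_{i\in J}|Q(\xi_i)|+Dr+rN^*\Big)\,\Big|\,\mathcal F\Big].$$
Cauchy–Schwarz gives $\mathbb E\omega_J\le Ce^{-cr}$. ∎

### 4.4 Summing the errors

We claim that, for every site $k$ and every real $\ell\ge1$,
$$\mathbb P\big(|S_k-B_k|>C(\ell+\log n)\big)\le Ce^{-c\ell}.\tag{4.9}$$
For $\ell>n$, this follows from (2.2) and Gaussian tails. Otherwise use (4.2) and (4.3) with $T=k-\ell$. In the integral, $R=k-t$ lies in $[\ell,2n]$.

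*The terminal terms.* Let $g=G_T(\cdot,k)$. The first term of (4.2) is
$$\sum_y\nabla g(y)X_y-\sum_bg(b)W_T(b).$$
By Lemma 4.1, $|\nabla g|\le1$ and $\sum(\nabla g)^2+\sum V_Tg^2=g(k)\le C\ell$. The second term is Gaussian with covariance $g(k)\,\mathrm{Id}$. By (2.2), each terminal term $\Xi$ satisfies $\mathbb Ee^{c|\Xi|}\le Ce^{C\ell}$.

*Blocks with $r_J\le\ell$.* Put $\widetilde Z_J=\min(r_J,1)Z_J$. Then $\mathbb Ee^{c|\widetilde Z_J|}\le Ce^{C\ell}$. For $r_J>1$, this follows from (2.2) and (4.4). For $r_J\le1$, use $|J|=1$ and the fact that $N_J$ has variance at most $C(t-s'+2)\le C/r_J$.

By (4.5), these blocks contribute at most
$$C\int_{-n}^TR^{-3}\sum_{r_J\le\ell}r_J\max(r_J,1)\,\big|\mathbb E[\widetilde Z_J\mid\mathcal F_t]\big|\,dt .$$
The weights are deterministic, with total mass at most $C\ell^2\int_\ell^\infty R^{-3}dR\le C$. By Jensen's inequality, this contribution $\Xi$ also satisfies $\mathbb Ee^{c\Xi}\le Ce^{C\ell}$.

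*Blocks with $r_J>\ell$.* There is at most one such block per dyadic scale. Apply (4.5) and Lemma 4.2. The terms $\omega_J$ contribute a variable with mean at most $Ce^{-c\ell}$. The constant terms contribute at most $C\int_1^{2n}dR/R\le C\log n$.

For the remaining terms, put $\psi(u)=\min(u,1/u)^{1/2}$. We have
$$\sum_{j\le i}2^{(j-i)/2}\min(2^j/R,\,R/2^j)^2\le C\psi(R/2^i).$$
After the substitution $R=2^iu$, these terms contribute at most $C\Phi$, where
$$\Phi=\int_0^\infty\psi(u)\sum_{i=0}^{\nu}p_i(k-2^iu)\,\frac{du}u .$$

Fix $u$. Put $t_i=k-2^iu$ and $m(u)=\lceil\log_2(1+2/u)\rceil$. Then $t_{i+m(u)}\le t_i-2^{i+1}$. Applying (4.6) successively along any residue class of $i$ modulo $m(u)$ gives
$$\mathbb E\exp\sum_{i\text{ in the class}}p_i(t_i)\le2^{\nu+1}=2n.$$
By convexity, $\mathbb E\exp\big(m(u)^{-1}\sum_ip_i(t_i)\big)\le2n$. Since $\int_0^\infty m(u)\psi(u)\,du/u<\infty$, another use of Jensen's inequality gives $\mathbb Ee^{c\Phi}\le2n$.

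Markov's inequality, applied to each contribution, proves (4.9).

The coupling does not depend on $k$ or $\ell$. Take $\ell=1+C\log n+x$ and a union bound over $k$. This gives
$$\mathbb E\exp\Big(c\max_{k\le n}|S_k-B_k|\Big)\le n^C .$$

Finally, apply the construction independently to consecutive groups of letters of lengths $n_i=2^{2^i}$. Concatenate the Gaussian walks and interpolate by Brownian bridges. Each junction adds an error of at most $D$. The groups that meet $[1,n]$ satisfy $\sum\log n_i\le C\log(2n)$. Multiplying their exponential moments and applying Markov's inequality proves Theorem 1. ∎

## 5. Random clocks

A direct time change would introduce an error of order $t^{1/4}$. We avoid it with a Poisson clock, an idea used in [MR, BaS].

**Proposition 5.1.** *Let $(Q,T):A^*\to\mathbb R^d\times\mathbb R$ satisfy the hypotheses of Theorem 1. Write $Q_n,T_n$ for its values on $\xi_1\cdots\xi_n$, and suppose that $T_n/n\to\tau>0$. Let $(Z_t)$ be a process such that, almost surely and for every $C$,*
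$$\sup\{|Z_t-Q_n|:\ |t-T_n|\le C\log n\}=O(\log n).$$
*Then $Z$ has the KMT property.*

*Proof.* Choose $m$ so that $Q-mT$ has zero drift. Theorem 1 and Gaussian regression give
$$T_n=\tau n+B'_n+O(\log n),\qquad Q_n-mT_n=\beta B'_n+B''_n+O(\log n),$$
where $\beta\in\mathbb R^d$ and the Brownian motions $B',B''$ are independent.

Suppose that $s=s(t)\ge0$ satisfies $\tau s+B'_s=t+O(\log t)$. Taking $n=\lfloor s\rfloor$ in the hypothesis gives
$$Z_t-mt=\beta(t-\tau s)+B''_s+O(\log t).\tag{5.1}$$
If $B'=0$, take $s=t/\tau$, and we are done.

Otherwise put $h=\operatorname{Var}(B'_1)/\tau^2$. An exponential variable of mean $\tau h$ has variance $\operatorname{Var}(B'_h)$. By Theorem 1 for sums, we can construct i.i.d. such variables $e_i$, from $B'$ and independent randomness, so that
$$e_1+\dots+e_k=\tau hk+B'_{hk}+O(\log k).$$
Let $\mathcal N$ be the Poisson process with these waiting times. It is independent of $B''$, and (5.1) holds with $s=h\mathcal N_t$. The process
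$$\beta(t-\tau h\mathcal N_t)+B''_{h\mathcal N_t}$$
is a centred Lévy process with exponential moments. Apply Theorem 1 to its unit increments. Its oscillation on $[n,n+1]$ is $O(\log n)$ almost surely. ∎

In each application below, $Z$ is within $O(1)$ of $Q_n$ at a time $T_n+O(1)$, with random constants allowed. Moreover, $Z$ oscillates by $O(\log t)$ on intervals of length $O(\log t)$ near $t$. This is because its increments are either bounded or dominated by i.i.d. variables with an exponential moment. So the hypothesis on $Z$ will always hold.

## 6. Proof of Theorem 2

We use the setting of [CDKM]. Let $f$ be a map of a bounded metric space. It is *nonuniformly expanding with exponential tails* if there are a subset $Y$, a probability measure $\lambda$ on $Y$, a countable partition $\{Y_a\}$ into sets of positive measure, and return times $\tau(a)\ge1$ with the following properties.

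* The map $F=f^{\tau(a)}:Y_a\to Y$ is a nonsingular bijection modulo null sets.
* There are $\Lambda>1$ and $\eta\in(0,1]$ such that, for $x,y\in Y_a$ and $0\le k\le\tau(a)$,
$$d(Fx,Fy)\ge\Lambda d(x,y),\qquad d(f^kx,f^ky)\le Cd(Fx,Fy).$$
The inverse Jacobian $\mathcal J=d\lambda/d(\lambda\circ F)$ satisfies $|\log\mathcal J(x)-\log\mathcal J(y)|\le Cd(Fx,Fy)^\eta$.
* The return time $\tau$ has an exponential moment.

It is standard that $F$ has an ergodic invariant probability equivalent to $\lambda$. The physical measure of $f$ is the law of a point $f^ky$, where $k<\tau(y)$ and the law of $y$ is absolutely continuous with respect to $\lambda$.

Put $\theta=\Lambda^{-\eta}$, and extend $\tau$ additively to words. The next lemma is a version of the regeneration results of Lalley [L] and Korepanov [K].

**Lemma 6.1.** *Let the law of $y$ be absolutely continuous with respect to $\lambda$. On an extension of the probability space, and after changing a finite initial segment, the $F$-itinerary of $y$ is a concatenation $w_1w_2\cdots$ of i.i.d. nonempty words. The variable $\tau(w_1)$ has an exponential moment, and every nonempty word has positive probability.*

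*Proof.* Two random sequences whose laws agree on shift-invariant events can be coupled so that they coincide after finite random shifts [AT]. By ergodicity, we may therefore assume that $y$ has law $\lambda$.

Let $\mathcal D_R$ be the set of probability densities whose logarithm is $R$-Lipschitz for $d^\eta$. These densities are bounded above and below by positive constants. Fix $R$ large. If $y$ has density in $\mathcal D_R$, then, given $y\in Y_a$, the point $Fy$ has a density $u\in\mathcal D_{\theta R+C}\subset\mathcal D_{R-1}$. For a fixed small $\epsilon>0$, every such density can be written as
$$u=\epsilon+(1-\epsilon)u',\qquad u'\in\mathcal D_R .$$

After each step, toss a coin that shows heads with probability $\epsilon/u$ at the current point. Given the previous symbols and coins, heads has probability $\epsilon$. After heads, the current point has law $\lambda$. After tails, it has density $u'$. Cutting the itinerary at the heads gives i.i.d. words.

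At each step, the conditional probability of the symbol $a$ is comparable to $\lambda(Y_a)$. So every word has positive probability. For small $c$, the conditional expectation of $e^{c\tau(a)}$ is also bounded by a constant less than $(1-\epsilon)^{-1}$. This gives the exponential moment. ∎

*Proof of Theorem 2(a).* Decrease $\eta$ so that the observable is $\eta$-Hölder. Suppose that the itineraries of two points begin with $w_1\cdots w_n$. Their Birkhoff sums up to time $\tau(w_1\cdots w_n)$ then differ by at most $CH_n$, where
$$H_n=\sum_{i\le n}\tau(w_i)\theta^{n-i}.$$

Fix $M>\mathbb E\tau(w_1)/(1-\theta)$. Let $\sigma$ be the first $n\ge1$ with $H_n\le M$. If $\sigma>n$, summing $H_1,\dots,H_n$ gives $\sum_{i\le n}\tau(w_i)>(1-\theta)Mn$. Hence $\sigma$ and $\tau(w_1\cdots w_\sigma)$ have exponential moments.

Group $w_1\cdots w_\sigma$ into one new letter, and restart. The new letters are i.i.d. At the end of any concatenation of them, $H_n\le M/(1-\theta)$.

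For a word $u$ in the new letters, let $T(u)=\tau(u)$. Let $Q(u)$ be the Birkhoff sum, up to time $T(u)$, of a chosen point in the cylinder of $u$. Changing this point changes the sum by a uniformly bounded amount. Therefore $Q$ is a quasimorphism, and $|Q|\le CT$. Proposition 5.1 applies. ∎

*Proof of Theorem 2(b) and (c).* Under a Gibbs measure, the first return of the one-sided shift to a symbol satisfies the assumptions above. By Lemma 6.1, after changing an initial segment, $x_0x_1\cdots$ is a concatenation of i.i.d. loops at that symbol. Their lengths have an exponential moment.

For (b), apply Proposition 5.1 with $T$ equal to the length.

For (c), the roof and the integral of the observable along a fibre are Hölder functions on the shift. Their Birkhoff sums of length $n$ vary by a bounded amount on each cylinder $[x_0\cdots x_{n-1}]$. They therefore define quasimorphisms $T$ and $Q$ on words of loops. Apply Proposition 5.1 again. ∎

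## 7. Proof of Theorem 3

We cut the random product into independent pieces that cannot cancel. The construction follows the cone renewal times of Sznitman and Zerner [SZ]. Related constructions for groups appear in [HMM, G2, P].

We treat both cases with the same notation.

**Hyperbolic spaces.** Put $|g|=d(o,go)$, and let $(x|y)$ be the Gromov product at $o$. For small $e_0>0$, there is a visual metric $\varrho$ on $X\cup\partial X$ with
$$ce^{-e_0(x|y)}\le\varrho(x,y)\le e^{-e_0(x|y)}\qquad(x\ne y).$$
Set $\Delta=\varrho$ and
$$\|g\|=e^{e_0|g|/2},\quad\gamma(g)=e^{-e_0|g|},\quad k(g)=e^{e_0|g|},\quad u(g)=go,\quad u^*(g)=g^{-1}o.$$

**Matrices.** Let $\gamma(g)$ be the ratio of the second singular value to the first, and let $k(g)=\|g\|\|g^{-1}\|$. Let $u(g),u^*(g)$ be corresponding top left and right singular directions. On projective space, using unit representatives, put $\varrho(x,y)=\min|x\pm y|$ and $\Delta(x,y)=|\langle x,y\rangle|$.

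In both cases $\Delta$ is 1-Lipschitz in each variable. Put $\alpha=\alpha(g,h)=\|gh\|/(\|g\|\|h\|)$. Then
$$\max\big(\Delta(u^*(g),u(h)),\,1/k(h)\big)\le\alpha\le1,\qquad\gamma(gh)\le\gamma(g)\gamma(h)/\alpha^2,\tag{7.1}$$
$$\varrho(u(gh),u(g))\le2\gamma(g)/\alpha,\qquad\varrho(u^*(gh),u^*(h))\le2\gamma(h)/\alpha.\tag{7.2}$$
For hyperbolic spaces, these follow from $\alpha=e^{-e_0(g^{-1}o|ho)}$ and $(gho|go)=|g|-(g^{-1}o|ho)$. For matrices, they follow from the singular value decomposition and the submultiplicativity of $\|\wedge^2g\|$.

We use one known estimate. For some $\kappa>0$,
$$\mathbb P\big(\gamma(\Pi_n)>e^{-2\kappa n}\big)\le Ce^{-cn}.\tag{7.3}$$
For hyperbolic spaces, this is linear progress with exponential bounds [G2]. For matrices, it follows from the simplicity of the top Lyapunov exponent and large deviations [BQ2].

**Lemma 7.1.** *Let $\xi_i$ be i.i.d. letters whose labels $g_i=g(\xi_i)$ satisfy either hypothesis of Theorem 3. After a finite initial segment is deleted, the sequence of letters splits into i.i.d. words whose length has an exponential moment. These words lie in a set $A'$ such that the logarithm of the norm of the product is a quasimorphism on $(A')^*$.*

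*Proof. Step 1: a reference direction.* Put $\eta_i=\gamma(\Pi_i)k(g_{i+1})$. By (7.1)–(7.3),
$$\varrho(u(\Pi_{i+1}),u(\Pi_i))\le2\eta_i,\qquad\mathbb P(\eta_i>e^{-\kappa i})\le Ce^{-ci}.$$
So $u(\Pi_n)$ converges almost surely to a point of $\partial X$, or of projective space. Fix $\zeta$ in the support of the law of the limit.

There are $c_0\in(0,1)$ and $L,p_0>0$ such that, for every $g$,
$$\mathbb P\big(\exists\,1\le i\le L:\ \Delta(u^*(g\Pi_i),\zeta)+\gamma(g\Pi_i)\ge2c_0\big)\ge p_0.\tag{7.4}$$
In the hyperbolic case, choose $b$ in the support with $b\zeta\ne\zeta$. Since $b\zeta\ne b^2\zeta$, one of the products $(g^{-1}o|b^j\zeta)$, $j=1,2$, is bounded independently of $g$. The same then holds for $((gb^j)^{-1}o|\zeta)$.

In the matrix case, irreducibility gives finitely many products $b_j$ of elements of the support such that the vectors $b_j\zeta$ span. For each $g$, there is then a $j$ such that $|gb\zeta|\ge c\|gb\|$ for all $b$ in a fixed neighbourhood of $b_j$. Now use $|h\zeta|/\|h\|\le\Delta(u^*(h),\zeta)+\gamma(h)$.

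*Step 2: the cone event.* Put $\epsilon=c_0/4$. Let $\mathcal G$ be the set of sequences satisfying
$$\prod_{i\le p}k(g_i)\le M,\qquad\varrho(u(\Pi_p),\zeta)\le\epsilon/2,\qquad\eta_i\le e^{-\kappa i}\ \text{ for all }i\ge p .$$
Choose first $p$ and then $M$ large. Then $\mathbb P(\mathcal G)>0$, and on $\mathcal G$ we have $\varrho(u(\Pi_i),\zeta)\le\epsilon$ for all $i\ge p$.

Let $\vartheta$ be the first time at which a condition is seen to fail. Thus $\vartheta=p$ if one of the first two conditions fails. Otherwise $\vartheta=i+1$ for the first failing $\eta_i$. This is a stopping time, $\mathcal G=\{\vartheta=\infty\}$, and $\mathbb P(n<\vartheta<\infty)\le Ce^{-cn}$.

Put $\epsilon'=\min(c_0^2/16,\,M^{-2}e^{-\kappa p})$. Call a time $n\ge p$ *ready* if
$$\Delta(u^*(\Pi_n),\zeta)\ge c_0,\qquad\gamma(\Pi_n)\le\epsilon'e^{-\kappa n}.$$
Let $A'$ be the set of words whose length $n$ is ready and satisfies $\vartheta>n$. We claim that
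$$w\mathcal G\subset\mathcal G\qquad(w\in A').\tag{7.5}$$
Use primes for the sequence that follows $w$. For $0\le i<p$, (7.1) gives $\eta_{n+i}\le M^2\gamma(\Pi_n)$. For $i\ge p$, it gives $\alpha(\Pi_n,\Pi_i')\ge c_0/2$, and hence $\eta_{n+i}\le4c_0^{-2}\gamma(\Pi_n)\eta_i'$. In both cases $\eta_{n+i}\le e^{-\kappa(n+i)}$. This proves (7.5).

*Step 3: bounded defect.* Identify words with their products. Every nonempty product $v$ of words in $A'$ satisfies
$$\varrho(u(v),\zeta)\le\epsilon,\qquad\Delta(u^*(v),\zeta)\ge c_0-\epsilon .$$
The first inequality follows from (7.5). The second follows by induction. If $v=v'w$ with $w\in A'$, then $\alpha(v',w)\ge c_0-2\epsilon=c_0/2$. By (7.2), $\varrho(u^*(v),u^*(w))\le4\epsilon'/c_0\le\epsilon$.

Hence $c_0/2\le\alpha(v,v')\le1$ for any two such products. This is the quasimorphism property.

*Step 4: renewal.* At the first ready time, start an *attempt*, which succeeds if the future sequence lies in $\mathcal G$. If it is seen to fail, start another at the first ready time at or after the failure. Let $\tau$ be the starting time of the first successful attempt.

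The number of attempts is geometric. By the strong Markov property, the total duration of the failed attempts has an exponential moment. By (7.3) and (7.4), there are at least $cn$ ready times in $[1,n]$, except with probability $Ce^{-cn}$. If $\tau>n$, all these times lie within failed attempts. Hence $\tau$ has an exponential moment.

Let $E_n$ be the event that an attempt starts at $n$. It depends only on the first $n$ letters. Let $\mathcal G_n$ be the event that the sequence after time $n$ lies in $\mathcal G$. By (7.5),
$$\{\tau=n\}=E_n\cap\mathcal G_n,\qquad\mathcal G\cap\{\tau=n\}=E_n\cap\{\vartheta>n\}\cap\mathcal G_n .$$
So under both $\mathbb P$ and $\mathbb P(\cdot\mid\mathcal G)$, the sequence after $\tau$ is independent of the first $\tau$ letters and has law $\mathbb P(\cdot\mid\mathcal G)$. Under the conditioned law, the first $\tau$ letters form a word of $A'$. Iteration proves the lemma. ∎

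Suppose that $H(\xi_1)\ge0$ has an exponential moment. Then so does the sum of $H$ over one of the new words, because
$$\mathbb P\Big(\sum_{i\le\tau}H(\xi_i)>Cn\Big)\le\mathbb P(\tau>n)+\mathbb P\Big(\sum_{i\le n}H(\xi_i)>Cn\Big).\tag{7.6}$$
Theorem 3 now follows from Proposition 5.1, with $Q=\log\|\cdot\|$ and $T$ the length. ∎

## 8. Proof of Theorem 4

**(a)** By Lemma 6.1, after changing an initial segment, the symbolic sequence is a concatenation of i.i.d. loops. Every loop has positive probability, so their labels satisfy the hypotheses of Theorem 3(a).

Group the loops by Lemma 7.1. Then apply Proposition 5.1, with $Q$ the displacement and $T$ the number of symbols. The moment hypothesis follows from (7.6), and the drift is positive by (7.3).

The same proof works in the time of a suspension flow with Hölder roof. In that case, take $T$ as in the proof of Theorem 2(c).

**(b)** Put $G=\Gamma/N$. Let $Y_0\subset Y$ be the quotient by $N$ of the convex hull of the limit set. It is a geodesic space for $d_Y$, and $G$ acts on it properly and cocompactly. So $Y_0$ is Gromov hyperbolic. We may take $o\in Y_0$, and we also write $o$ for a lift to $X$.

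By Constantine, Lafont and Thompson [CLT], the geodesic flow on the non-wandering set of $X/\Gamma$ is a Hölder factor of a suspension flow, with Hölder roof, over a transitive subshift of finite type. Hölder equilibrium states come from Gibbs measures.

Pass to cylinders of small diameter and choose lifts, as in [AS, §5]. The symbols then carry labels $g(\cdot)\in\Gamma$ with the following property. At its $n$-th return to the base, a lift of the geodesic coded by $x$ is within bounded distance of $g(x_0)\cdots g(x_{n-1})o$.

Let $\Gamma_a$ be the semigroup of labels of loops at a symbol $a$, and let $G_a$ be its image in $G$. To apply (a), we must show that $G_a$ is non-elementary.

For each $g\in\Gamma$, some geodesic with endpoints in the limit set passes within a uniformly bounded distance of $o$ and then of $go$. Also, each admissible word extends to a loop at $a$ by adding a bounded number of symbols. Hence
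$$\Gamma=E\,\Gamma_aE\quad\text{for some finite set }E\subset\Gamma.\tag{8.1}$$

Suppose that $G_a$ lay in a virtually cyclic subgroup. By (8.1), finitely many cosets of virtually cyclic subgroups would cover $G$. By B. H. Neumann's lemma, $G$ would be virtually cyclic, which is a contradiction.

A torsion subsemigroup is a subgroup, and torsion subgroups of hyperbolic groups are finite. So $G_a$ contains a loxodromic $h$. It also contains an element $b$ outside the virtually cyclic stabilizer of the pair of fixed points of $h$. For large $n$, the element $bh^n$ is loxodromic and shares no fixed point with $h$.

Thus (a) applies. It gives the asserted approximation with $m>0$.

If $N=\{1\}$, then $d_Y(o,\mathbf c(t))=t+O(1)$, so $\sigma=0$.

Suppose that $N\neq\{1\}$. Since $\Gamma$ acts freely, it is torsion-free, so $N$ is infinite. By (8.1), infinitely many elements of $\Gamma_a$ lie in one coset of $N$. So there are loops $w,w'$ with the same label in $G$ and with $T(w')-T(w)$ as large as we wish. Since $T$ is a quasimorphism, we can choose them so that replacing $w$ by $w'$ in any word increases $T$ by at least $1$.

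Consider the first $n$ i.i.d. loops given by Lemma 6.1. Let $D_n$ be their displacement in $Y_0$ and $T_n$ their duration. Condition on everything except the choices between $w$ and $w'$ at the positions where one of them occurs. With probability tending to one, there are at least $cn$ such positions.

Under this conditioning, $D_n$ is fixed and the choices are i.i.d. The choices for which $T_n$ lies in a given interval of length less than $1$ form an antichain. By the LYM inequality, this antichain has probability $O(n^{-1/2})$. Therefore
$$\mathbb P\big(|D_n-mT_n|\le n^{1/4}\big)\to0 .$$
If $\sigma$ were zero, we would have $D_n-mT_n=O(\log n)$ almost surely. This contradiction shows that $\sigma>0$. ∎
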